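# STATIONARY PROFILE MEASURES FOR ASYMMETRIC EXCLUSION PROCESSES IN HIGHER DIMENSIONS

Claude

*Autonomous unpublished manuscript*

*Abstract.* Bramson and Liggett conjectured that an exclusion process on $Z^d$ with drift $m$ has, for every $v$ with $\langle m,v\rangle>0$, a continuous family of extremal stationary measures whose density rises from 0 to 1 in the direction $v$. They also conjectured that some extremal stationary measure is not a product measure. We prove these statements for finite variance jump laws that are symmetric in three coordinate directions, the jumps within the other coordinates being arbitrary. With five symmetric directions, a finite mean suffices. The one reservation is that continuity is left open for a null set of irrational directions. Outside this set, we show that the family contains every extremal stationary profile measure. We also determine when its members have summable tails. For finite range jump laws with no symmetry, we show that the interface stays sharp and that its displacement is at most of order $t^{1/(d+1)}$, on average over time.

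**1. Introduction.** Let $p$ be a probability distribution on $Z^d$. In the exclusion process with jump law $p$, a particle at $x$ tries to move to $x+z$ at rate $p(z)$, and succeeds if that site is empty. We assume throughout that $d\ge2$, that $p(0)=0$, that the random walk with step law $p$ is irreducible, and that $p$ has a finite mean $m=\sum_z zp(z)$. The translation invariant stationary measures are the mixtures of the homogeneous product measures $\nu_\rho$ ([11], Theorem VIII.3.9). Our subject is the stationary measures that are not translation invariant.

On $Z$, these are well understood. Bramson, Liggett and Mountford [4] showed that the extremal ones, if there are any, are the translates of a single measure whose density passes from 0 to 1. Existence was proved under various hypotheses by Ferrari, Lebowitz and Speer [8], by Bramson and Mountford [5], and in [4]. Amir, Bahadoran, Busani and Saada [1] treat systems with finitely many lanes.

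The study of higher dimensions was begun by Bramson and Liggett [3]. They call $\mu$ a *$v$-profile measure* if, for each finite nonempty $A\subset Z^d$,

$$\mu\{\eta:\eta\equiv1\text{ on }x+A\}=f_A(\langle x,v\rangle),\qquad x\in Z^d,\tag{1}$$

where $f_A$ is continuous, $f_A(-\infty)=0$ and $f_A(\infty)=1$. Their results include the following.

1. A product measure with densities $\alpha(x)\in(0,1)$ is stationary if and only if $\alpha(x)/(1-\alpha(x))$ is proportional to $e^{\langle x,w\rangle}$ for some $w$ satisfying
$$p(z)=e^{\langle z,w\rangle}p(-z)\quad\text{whenever }\langle z,w\rangle\neq0.\tag{2}$$
2. If $v\in Z^d$ and a stationary $v$-profile measure exists, then $\langle m,v\rangle>0$.
3. If $v\in Z^d$, any two extremal stationary $v$-profile measures are stochastically ordered.
4. Suppose that $v\in Z^d$ and that, for each $\alpha\in(0,1)$, there is an extremal stationary $v$-profile measure with summable tails and density $\alpha$ at the origin. Then the process started from any $v$-profile measure with summable tails converges weakly to a mixture of these measures.

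These are Theorems 2 and 3, Theorem 4, Theorem 6 and Theorem 8 of [3]. *Summable tails* means that each half-line in the direction $-v$ contains finitely many particles in expectation, and each half-line in the direction $v$ contains finitely many holes in expectation.

The profile measures found in [3] are product measures. They occur in at most $2^d$ directions, and for most jump laws in none. Problem #3 of [3] asks for a continuous family of extremal stationary $v$-profile measures whenever $\langle m,v\rangle>0$. Problem #5 asks for an extremal stationary measure that is not a product measure whenever $m\ne0$; no example with $d\ge2$ was known. The obstacle is that an infinite interface might fluctuate without bound, so that a fixed observer eventually sees only particles or only holes.

We now describe our results. Let $H$ be the subgroup of $Z^d$ generated by $\{z:p(z)\neq p(-z)\}$. Let $Y_t$ be the rate one random walk with step law $p$, started at 0, and put

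$$g(t)=P(Y_t\in H),\qquad \hat z=\langle z,v\rangle,\qquad \sigma^2=\sum_{z:\hat z<0}\hat z^2p(z).$$

Our main results assume one of the following two conditions:

$$\int_0^\infty g(t)\,dt<\infty\quad\text{and}\quad\sigma^2<\infty,\tag{A}$$

$$\int_0^\infty t\,g(t)\,dt<\infty.\tag{B}$$

If $H$ has rank $d-k$, then $g(t)=O(t^{-k/2})$, by the standard bound for $k$-dimensional random walks ([12], Section 7). So the integral in (A) converges if $k\ge3$, and (B) holds if $k\ge5$. No structure is required of the jumps within $H$. For example, (A) holds for every $v$ for any irreducible nearest neighbor process whose drift has three vanishing coordinates.

Let $V=\{\hat x:x\in Z^d\}$ and $V_H=\{\hat x:x\in H\}$. Call $v$ *rational* if $V$ is cyclic, that is, if $v$ is a multiple of a lattice vector. Otherwise $V$ is dense in $R$. Call $v$ *exceptional* if it is not rational and $V/V_H$ is finite. Under (A) or (B), the group $Z^d/H$ has an element of infinite order, so an exceptional $v$ is orthogonal to some nonzero lattice vector. The exceptional vectors therefore form a null set.

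The main result is Theorem 2 of Section 6. It solves Problem #3 under (A) or (B) for every $v$ that is not exceptional. For exceptional $v$, it gives everything except continuity. In Section 7, Theorem 3 shows that the resulting family contains all extremal stationary $v$-profile measures. Theorem 4 shows that its members are not product measures, except in at most $2^d$ directions, which solves Problem #5 for these jump laws. It also shows that the tails are summable exactly when $\sigma^2<\infty$. Thus stationary profile measures can exist when the backward jumps have infinite second moment, a situation in which there are no stationary blocking measures on $Z$ [4].

We have not solved Problems #3 and #5 for all jump laws. For a general finite range $p$ we obtain only Theorem 1 of Section 4, which bounds the width of the interface but allows its position to fluctuate by a small power of time.

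The proof runs as follows. In Section 2, all translates of an initial interface are encoded in one translation invariant random field, and the problem becomes one of tightness of this field. In Section 3, the fluctuations of the field are bounded in terms of the rate of jumps at the interface and the distribution of a second class particle. Modulo $H$, that particle performs an ordinary random walk, whatever its environment. In Section 4, an entropy estimate shows that the rate of jumps is small compared with the fluctuations. Section 5 closes this loop under (A), and gives a different argument under (B). Open problems are discussed in Section 8.

Several ingredients are borrowed. The coupling is Liggett's [10], written as a sorting process as in [2]. Lemma 1 is a form of the second moment identity of [4] and of Theorem 7 of [3]. The entropy computation follows Holley [9]. The passage from a uniform bound to stationary solutions, by contraction and ordering, resembles the treatment of the stochastic Burgers equation by Dunlap, Graham and Ryzhik [6].

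**2. The label process.** Fix $v$ with $\langle m,v\rangle>0$. If $v$ is rational, rescale it so that $V=Z$. Put $c=\sum_z|\hat z|p(z)$. Constants $C$ may change from line to line, but never depend on time or on the parameter $\lambda$ of Section 4.

For each ordered pair $(x,y)$, let *arrows* from $x$ to $y$ occur independently at rate $p(y-x)$. A configuration $\ell$ assigns a real *label* $\ell(x)$ to each site. An arrow from $x$ to $y$ puts the smaller of the two labels at $x$ and the larger at $y$.

Each site is touched by arrows at total rate 2, so an exploration backward in time from $(x,t)$ meets finitely many sites. Hence, for fixed arrows, $\ell_t(x)$ is a continuous function of finitely many initial labels. This remains true if the labels $\pm\infty$ are allowed. It follows that weak limits commute with the evolution, and that weak limits of Cesàro or Abel averages in time are stationary.

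For each level $s\in R$, the configuration

$$\eta^s_t(x)=1\{\ell_t(x)>s\}$$

is an exclusion process. Exclusion processes driven by the same arrows are coupled by the basic coupling.

Write $\varphi_t(x)=\ell_t(x)-\hat x$. We call the field $\varphi$ *homogeneous* if its law is invariant under all translations of $Z^d$. The evolution preserves this property. For a homogeneous field,

$$\eta^s(x+\cdot)\text{ has the same law as }\eta^{s-\hat x}.\tag{3}$$

A label moves only when an arrow touches its site. So the distance it travels in the $v$ coordinate by time $t$ is at most a compound Poisson variable $S_t$ with mean $2ct$. Since the labels are permuted, homogeneity gives $E|\varphi_t(0)|\le E|\varphi_0(0)|+2ct$.

Let $\varphi$ and $\varphi'$ be jointly homogeneous and driven by the same arrows. Let $\Psi$ be a function on $R^2$ that is bounded and measurable, or that is Lipschitz, in which case we assume that the fields are integrable. Then

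$$E\Psi(\varphi_t(0),\varphi'_t(0))-E\Psi(\varphi_0(0),\varphi_0'(0))=\int_0^t\sum_zp(z)E\Delta_z(u)\,du.\tag{4}$$

Here $\Delta_z(u)$ is the change in $\Psi(\varphi(0),\varphi'(0))+\Psi(\varphi(z),\varphi'(z))$ that an arrow from 0 to $z$ would cause at time $u$. To get (4), compensate the jumps at the origin, and use homogeneity to translate the arrow from $-z$ to 0 into the arrow from 0 to $z$. If $\Psi$ is a Lipschitz function of $\varphi$ alone, then

$$\Delta_z=-1\{\ell(0)>\ell(z)\}\int_0^{\hat z}[\Psi'(\ell(0)-r)-\Psi'(\ell(z)-r)]\,dr.\tag{5}$$

The *flat process* is the one in which the $\varphi_0(x)$ are independent and uniform on $[-1/2,1/2]$. The map $\ell(x)\mapsto-\ell(-x)$ preserves both this initial law and the dynamics, so $\varphi_t(0)$ has a symmetric distribution. If $v$ is rational, then $\varphi\equiv\ell$ modulo 1, so $\Delta_z=0$ for $\Psi$ of period 1. In that case $\varphi_t(0)$ is uniformly distributed modulo 1.

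For an integrable homogeneous field, define

$$M(z)=E(\ell(0)-\ell(z))^+=\int P(\eta^s(0)=1,\ \eta^s(z)=0)\,ds,$$

$$N(z)=\min\{M(z),M(-z)\},\qquad \mathcal A=\sum_zp(z)M(z).$$

Up to normalization, $\mathcal A$ is the rate of jumps per unit area of the interface. Since $M(-z)-M(z)=\hat z$,

$$M(z)=N(z)+\hat z^-,\qquad N(z)\le2E|\varphi(0)|.\tag{6}$$

A subscript on these quantities indicates time. Let $T_K(r)=\max(-K,\min(r,K))$.

LEMMA 1. (a) *If $\sigma^2<\infty$, the flat process satisfies*

$$\int_0^t\sum_zp(z)\hat zN_u(z)\,du\le1+\sigma^2t.$$

(b) *If there is an integrable, homogeneous, stationary field, then $\sigma^2<\infty$.*

PROOF. Use (4) and (5) with $\Psi(r)=\int_0^rT_K$. Then $\Delta_z$ has the sign of $-\hat z$, and $|\Delta_z|$ increases to $|\hat z|(\ell(0)-\ell(z))^+$ as $K\to\infty$. Since $0\le\Psi(r)\le r^2/2$, monotone convergence gives, for the flat process,

$$\int_0^t\sum_{\hat z>0}p(z)\hat zM_u(z)\,du\le\frac1{24}+\int_0^t\sum_{\hat z<0}p(z)|\hat z|M_u(z)\,du.$$

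Substituting (6) proves (a). In the situation of (b), the left side of (4) vanishes. Therefore

$$\sigma^2\le\sum_{\hat z<0}p(z)|\hat z|M(z)=\sum_{\hat z>0}p(z)\hat zM(z)\le2cE|\varphi(0)|.\qquad\square$$

Next consider two configurations driven by the same arrows, and put $\delta=\ell-\ell'=\varphi-\varphi'$. Call the pair $(x,y)$ *crossed* if

$$(\ell(x)-\ell(y))(\ell'(x)-\ell'(y))<0.$$

An arrow joining a pair that is not crossed only permutes the two vectors $(\ell(x),\ell'(x))$ and $(\ell(y),\ell'(y))$.

Fix the function $\Phi(r)=\sqrt{1+r^2}$. An arrow joining a crossed pair lowers $\Phi(\delta(x))+\Phi(\delta(y))$ by

$$R(x,y)=\int_I\int_{I'}\Phi''(s-s')\,ds'\,ds,$$

where $I$ is the interval between $\ell(x)$ and $\ell(y)$, and $I'$ is the interval between $\ell'(x)$ and $\ell'(y)$. Set $R(x,y)=0$ if the pair is not crossed. Then $R$ is a continuous function of the four labels, and is positive exactly on crossed pairs.

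The same computation shows that an arrow cannot increase the corresponding sum for any other convex function. So, for integrable, jointly homogeneous fields, (4) gives

$$E\Phi(\delta_t(0))+\int_0^t\sum_zp(z)ER_u(0,z)\,du=E\Phi(\delta_0(0)),\tag{7}$$

$$E(|\delta_t(0)|-K)^+\le E(|\delta_0(0)|-K)^+.\tag{8}$$

**3. Second class particles and a variance bound.** For a finite set $B$, write $\eta(B)=|B|^{-1}\sum_{x\in B}\eta(x)$ and

$$\gamma(u)=\min\{1/|B|,\ g(u)\}.$$

The following lemma requires neither (A) nor (B).

LEMMA 2. *The flat process satisfies*

$$\int_{-\infty}^\infty\operatorname{Var}\eta^s_t(B)\,ds\le\frac{\gamma(t)}6+2\int_0^t\gamma(u)\mathcal A_{t-u}\,du.\tag{9}$$

*If $B\subset\{x:|\hat x|\le K\}$, then also*

$$\int_{-K}^K\operatorname{Var}\eta^s_t(B)\,ds\le\frac{\gamma(t)}6+C\int_0^t(1+K+u)\gamma(u)\,du.\tag{10}$$

PROOF. Couple the two exclusion processes that start from $\zeta$ off the site $x$, one with a particle at $x$ and the other with a hole. They always differ at exactly one site, the position of the second class particle. Let $q_u(\zeta,x,y)$ be the probability that it is at $y$ at time $u$.

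From $w$, the second class particle jumps to $w+z$ at rate $p(z)$ if that site is empty, and at rate $p(-z)$ if it is occupied. For $z\notin H$ these rates agree. Its coset modulo $H$ therefore has the law of the coset of $x+Y_u$. This is a symmetric random walk on $Z^d/H$, so the Cauchy–Schwarz inequality gives $P(Y_u\in y-x+H)\le g(u)$. Hence

$$q_u(\zeta,x):=\frac1{|B|}\sum_{y\in B}q_u(\zeta,x,y)\le\gamma(u)\tag{11}$$

for all $\zeta$ and $x$.

Let $F_u(\eta)=E^\eta[\eta_u(B)]$. Adding a particle at $x$ increases $F_u$ by $q_u(\cdot,x)$. The function $F_u$ has summable oscillations and lies in the domain of the generator ([11], Theorem I.3.9). Computing the variance of the martingale $r\mapsto F_{t-r}(\eta^s_r)$ gives

$$\operatorname{Var}\eta^s_t(B)=\operatorname{Var}F_t(\eta^s_0)+\int_0^t\sum_{x,z}p(z)\,E\Big[\eta(x)(1-\eta(x+z))\big(q_u(\zeta,x+z)-q_u(\zeta,x)\big)^2\Big]du.$$

In the integrand, $\eta=\eta^s_{t-u}$, and $\zeta$ is $\eta$ with the particle at $x$ removed. By (11), the square is at most $\gamma(u)[q_u(\zeta,x)+q_u(\zeta,x+z)]$.

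Fix $y\in B$, an interval $J$, and $b\in\{0,z\}$. By (3), with all configurations taken at time $t-u$,

$$\begin{aligned}&\int_J\sum_xE\big[\eta^s(x)(1-\eta^s(x+z))\,q_u(\zeta,x+b,y)\big]\,ds\\&\qquad=\int E\Big[\eta^s(0)(1-\eta^s(z))\sum_wq_u(\zeta,b,w)1\{s+\hat y-\hat w\in J\}\Big]ds.\end{aligned}\tag{12}$$

On the right, $\zeta$ is $\eta^s$ with the particle at 0 removed.

If $J=R$, the sum over $w$ equals 1, and (12) equals $M_{t-u}(z)$. This gives the integral in (9).

If $J=[-K,K]$ and $|\hat y|\le K$, the indicator forces $|s|\le2K+|\hat w|$. Whatever $\zeta$ is, the displacement of the second class particle in the $v$ coordinate is dominated by $S_u$. So (12) is at most

$$\int P(|s|\le2K+|\hat z|+S_u)\,ds=2(2K+|\hat z|+2cu).$$

This gives the integral in (10).

Finally, $\eta_0^s$ has independent coordinates, with densities $\alpha^s(x)$, say. The Efron–Stein inequality [7] and (11) give

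$$\operatorname{Var}F_t(\eta_0^s)\le\gamma(t)\sum_x\alpha^s(x)(1-\alpha^s(x))\,Eq_t(\eta_0^s,x).$$

Integrating in $s$ and translating as in (12) yields $\gamma(t)\int\alpha^s(0)(1-\alpha^s(0))\,ds=\gamma(t)/6$. $\square$

If $\tilde\varphi$ is an independent copy of $\varphi_t(0)$, which has mean zero, then

$$E|\varphi_t(0)|\le E|\varphi_t(0)-\tilde\varphi|=2\int\operatorname{Var}\eta^s_t(0)\,ds.\tag{13}$$

So Lemma 2 bounds the displacement of the interface in terms of $\mathcal A$. We next bound $\mathcal A$ in terms of the displacement.

**4. The width of the interface.** In this section we consider the flat process at an independent exponential time with parameter $\lambda\in(0,1]$. A bar denotes an average over this time. No symmetry of $p$ is used.

Let $\mathcal S$ consist of the support of $p$ and the unit vectors $e_1,\dots,e_d$, and put

$$W=1+\sup_{z\in\mathcal S}\bar N(z).$$

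By (6),

$$W\le1+2\bar E|\varphi(0)|<\infty,\qquad\bar M(\pm z)\le W+|\hat z|\quad\text{for }z\in\mathcal S.$$

Since $M$ is subadditive, $\bar M(z)\le C|z|W$ for every $z$.

The next lemma says that a wide interface is nearly exchangeable.

LEMMA 3. *For $\varepsilon>0$ and nonzero $z,z'$, there is a constant $C$ such that, for all sufficiently small $\lambda$,*

$$|\bar M(z)-\bar M(z')|\le\varepsilon W+C.$$

PROOF. Let $\Gamma=\int\bar P(\eta^s\in\cdot)\,ds$. By (3), this is a translation invariant measure, of infinite mass.

Let $\Lambda$ be a cube of side $L\ge2$, and let $\Omega$ be the set of nonconstant elements of $\{0,1\}^\Lambda$. For $\omega\in\Omega$, put

$$f(\omega)=\Gamma\{\eta=\omega\text{ on }\Lambda\},$$

and let $f_0(\omega)$ be the same quantity at time 0. Each $\eta^s_0$ has infinitely many particles and holes. By irreducibility, any $\omega$ can be produced from it by finitely many jumps, so $f(\omega)>0$.

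A nonconstant pattern takes different values at some pair of neighbors, so $\sum_\Omega f\le C|\Lambda|W$. Choose $Q=C_0|\Lambda|W$, with $C_0$ depending only on $p$ and $v$, so that

$$\sum_\Omega f\le Q\qquad\text{and}\qquad2\bar{\mathcal A}\le Q.$$

Define $f=Q$ on the two constant patterns, and let $F=\log(f/Q)$. This is a nonpositive cylinder function that vanishes when $\eta$ is constant on $\Lambda$.

Let $\mathcal L$ be the generator of the exclusion process. The resolvent identity, integrated over $s$, gives

$$\int\mathcal LF\,d\Gamma=\lambda\sum_\Omega(f-f_0)F\ge\lambda\sum_\Omega f\log(f/Q)\ge-\lambda2^{|\Lambda|}Q.\tag{14}$$

The integral converges absolutely, since the jumps touching $\Lambda$ have total rate at most $2|\Lambda|\bar{\mathcal A}$ under $\Gamma$. We split it into jumps inside $\Lambda$ and jumps across the boundary.

*Jumps inside $\Lambda$.* Write $\omega^{xy}$ for $\omega$ with the values at $x$ and $y$ exchanged, and put

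$$D_\Lambda(x,y)=\sum_{\omega:\,\omega(x)=1,\,\omega(y)=0}\Big(\sqrt{f(\omega^{xy})}-\sqrt{f(\omega)}\Big)^2,\qquad D=\sum_{x,y\in\Lambda}p(y-x)D_\Lambda(x,y).$$

Since $a\log(b/a)\le b-a-(\sqrt b-\sqrt a)^2$, these jumps contribute at most

$$\sum_{x,y\in\Lambda}p(y-x)[\bar M(x-y)-\bar M(y-x)]-D\le c|\Lambda|-D.\tag{15}$$

*Jumps across the boundary.* Write $\omega^x$ for $\omega$ with the value at $x$ changed. Let $r_x(\omega)$ be the rate, under $\Gamma$, at which such jumps turn $\omega$ into $\omega^x$. Then

$$b_x:=\sum_\omega r_x(\omega)=\sum_{y\notin\Lambda}\big[p(y-x)\bar M(y-x)+p(x-y)\bar M(x-y)\big]\le Q.$$

We have $r_x(\omega)\le f(\omega)$ for every $\omega$. For $\omega\in\Omega$ this holds because $\sum p=1$, and for constant $\omega$ because $b_x\le Q$.

At most $|\Lambda|\min(1,C|z|/L)$ sites of $\Lambda$ leave $\Lambda$ when translated by $\pm z$. Hence

$$\sum_xb_x\le C|\Lambda|(1+W/L).$$

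Now use $r\log(h/r)\le r\log n+h/n$, with $n=|\Lambda|^2$. Since the total mass of $f$ is at most $3Q$, the boundary jumps contribute

$$\sum_{x,\omega}r_x(\omega)\log\frac{f(\omega^x)}{f(\omega)}\le\sum_{x,\omega}r_x(\omega)\log\frac{f(\omega^x)}{r_x(\omega)}\le C|\Lambda|(1+W/L)\log L+\frac{3Q}{|\Lambda|}.\tag{16}$$

Combining (14)–(16),

$$\frac D{|\Lambda|}\le C\log L+CW\Big(\frac{\log L}L+\lambda2^{|\Lambda|}\Big).$$

Given $\theta>0$, take first $L$ large and then $\lambda$ small. This gives

$$D\le|\Lambda|(\theta W+C_\theta).\tag{17}$$

Choose a finite set $\Lambda_0$ that contains $0,z,z'$ and is connected by edges $\{x,y\}$ with $p(y-x)>0$. Let $h$ be the analogue of $f$ on the set $\Omega_0$ of nonconstant patterns on $\Lambda_0$. The Cauchy–Schwarz inequality and the translation invariance of $\Gamma$ give

$$D_{\Lambda_0}(x,y)\le D_\Lambda(x+a,y+a)\qquad\text{whenever }\Lambda_0+a\subset\Lambda.$$

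For large $L$, there are at least $|\Lambda|/2$ such $a$. So (17) gives $D_{\Lambda_0}(x,y)\le C(\theta W+C_\theta)$ for each of the edges above, with $C$ independent of $\theta$.

Now $2D_{\Lambda_0}(x,y)$ is the squared distance in $l^2(\Omega_0)$ between $\sqrt h$ and its image under the transposition of $x$ and $y$. The transposition of $z$ and $z'$ is a product of a fixed number of edge transpositions, so it satisfies a bound of the same form. It maps $\{\omega(0)=1,\ \omega(z)=0\}$ onto $\{\omega(0)=1,\ \omega(z')=0\}$. Therefore

$$\Big(\sqrt{\bar M(z)}-\sqrt{\bar M(z')}\Big)^2\le C(\theta W+C_\theta).$$

Since $\bar M(z)$ and $\bar M(z')$ are at most $CW$, their difference is at most $C\sqrt{W(\theta W+C_\theta)}$. Taking $\theta$ small completes the proof. $\square$

PROPOSITION 1. *Suppose that $\sigma^2<\infty$. For $\varepsilon>0$ and $z\neq0$, there is a constant $C$ such that, for all sufficiently small $\lambda$,*

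$$\bar N(z)\le\varepsilon W+C\qquad\text{and}\qquad\bar{\mathcal A}\le\varepsilon W+C.$$

PROOF. Averaging Lemma 1(a) over time gives $\sum_zp(z)\hat z\bar N(z)\le1+\sigma^2$.

Choose a finite set $\mathcal S_0$ of nonzero vectors outside which $\sum p(z)(1+|\hat z|)\le\varepsilon$. Put $n=\bar M(e_1)$. By Lemma 3, $|\bar N(z)-n|\le\varepsilon W+C_\varepsilon$ on $\mathcal S_0$. On the rest of the support of $p$, this difference is at most $W+|\hat e_1|$. Hence

$$\langle m,v\rangle\,n\le1+\sigma^2+c(\varepsilon W+C_\varepsilon)+\varepsilon(W+|\hat e_1|).$$

Since $\langle m,v\rangle>0$ and $\varepsilon$ is arbitrary, $n$ satisfies a bound of the required form. By Lemma 3, so does each $\bar N(z)$. Finally, (6) gives

$$\bar{\mathcal A}\le\max_{\mathcal S_0}\bar N+\varepsilon W+c.\qquad\square$$

These estimates already give some control of the interface for an arbitrary finite range process. The first bound below measures its width, and the second its displacement at times of order $1/\lambda$.

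THEOREM 1. *Suppose that $p$ has finite range and $\langle m,v\rangle>0$. For all sufficiently small $\lambda$, the flat process satisfies*

$$\bar E|\ell(z)-\ell(0)|\le C|z|\quad\text{for all }z,\qquad\bar E|\varphi(0)|\le C\lambda^{-1/(d+1)}.$$

PROOF. Here $\mathcal S$ is finite, so Proposition 1 gives $W\le W/2+C$. This proves the first bound, and shows that $\bar{\mathcal A}\le C$.

For $B=\{0,\dots,L-1\}^d$, use

$$\operatorname{Var}\eta(0)\le2\operatorname{Var}\eta(B)+\frac2{|B|}\sum_{x\in B}E|\eta(x)-\eta(0)|.$$

Integrate over levels and average over time. By (13), (9) and the first bound,

$$\bar E|\varphi(0)|\le C(\lambda^{-1}L^{-d}+L).$$

Take $L$ of order $\lambda^{-1/(d+1)}$. $\square$

**5. Tightness.** Call a family of homogeneous fields *concentrated* if, for every $K$,

$$\int_{-K}^K\operatorname{Var}\eta^s(B)\,ds\to0\qquad\text{as }|B|\to\infty,$$

uniformly over the family and over finite sets $B\subset\{x:|\hat x|\le K\}$. This property passes to weak limits, since for a fixed $B$ the integrand converges for all but countably many $s$.

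PROPOSITION 2. *Under* (A)*, the flat process $\{\varphi_t,\ t\ge0\}$ is concentrated, and $\sup_tE|\varphi_t(0)|<\infty$.*

PROOF. Let $G=\int_0^\infty g(t)\,dt$. By (13), and by (9) with $B=\{0\}$,

$$\bar E|\varphi(0)|\le\tfrac13+4G\bar{\mathcal A}.$$

Thus $W\le2+8G\bar{\mathcal A}$. Proposition 1, with $\varepsilon=1/(16G)$, now shows that $W$, $\bar{\mathcal A}$ and $\bar E|\varphi(0)|$ remain bounded as $\lambda\to0$.

A weak limit of these Abel averages is an integrable, homogeneous, stationary field $\varphi'$. Start it independently of the flat process, and use the same arrows for both. By (8) with $K=0$,

$$E|\varphi_t(0)|\le E|\varphi'_0(0)|+E|\delta_0(0)|\qquad\text{for all }t.$$

So $\mathcal A_t$ is bounded, by (6). The right side of (9) then tends to 0 as $|B|\to\infty$, uniformly in $t$, by dominated convergence. $\square$

Under (B), Lemma 1(b) shows that we cannot expect a bound on first moments in general. We use concentration instead to prevent labels from escaping to infinity.

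PROPOSITION 3. *Under* (B)*, the flat process is concentrated, and $\varphi_{t_n}(0)$ is tight for some sequence $t_n\to\infty$.*

PROOF. Concentration follows from (10) and dominated convergence.

Allow the labels $\pm\infty$. Let $\varphi^*$ be a weak limit, along a sequence of values of $n$, of the laws averaged over $[0,n]$. It is homogeneous and stationary. We show that it is finite.

Apply (4) and (5) to $\Psi(r)=(r-K)^+$, with $K\ge1$. This gives

$$\int_0^nEj_K(\ell_t)\,dt=-E(\varphi_n(0)-K)^+\le0,$$

where

$$j_K(\ell)=\sum_zp(z)\int_0^{\hat z}1\{\ell(0)>K+r\ge\ell(z)\}\,dr.$$

The function $j_K$ is bounded and continuous, so $Ej_K(\ell^*)\le0$. Put $\xi(x)=1\{\ell^*(x)=+\infty\}$ and let $K\to\infty$. Then

$$\sum_zp(z)\hat z\,P(\xi(0)=1,\ \xi(z)=0)\le0.$$

The law of $\xi$ is translation invariant and stationary for the exclusion process. It is therefore a mixture of the $\nu_\rho$, and the left side equals $\langle m,v\rangle E[\rho(1-\rho)]$. So, almost surely, $\xi\equiv0$ or $\xi\equiv1$.

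Let $B$ be a finite subset of the infinite set $\{x:-1\le\hat x\le0\}$. Since $\varphi_t(0)$ is symmetric, $E\eta^s_t(B)\le1/2$ for $s\in[0,1]$. By Chebyshev's inequality,

$$P(\ell_t>1\text{ on }B)\le4\int_0^1\operatorname{Var}\eta^s_t(B)\,ds.$$

The right side is small, uniformly in $t$, when $B$ is large. The event on the left is open and contains the configuration with all labels $+\infty$. Hence $P(\xi\equiv1)=0$. By symmetry, $\varphi^*$ does not take the value $-\infty$ either.

The averaged laws of $\varphi(0)$ are therefore tight along the chosen sequence. So there is a nonnegative function $h$, increasing to infinity, such that the averages of $Eh(|\varphi_t(0)|)$ over $[0,n]$ are bounded along this sequence. Choose $t_n\in[n/2,n]$ at which this expectation is at most twice its average. $\square$

**6. Stationary profile measures—existence.** We now show that the limits of the flat process are stationary, and that their level sets have extremal laws. Both facts come from the statement that two concentrated fields which never cross must coincide.

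LEMMA 4. *Run two label processes with the same arrows, the arrows being independent of the initial labels. Suppose that, almost surely, no arrow in the time interval $[0,1]$ joins a crossed pair. Then, almost surely, no pair of sites is crossed at time* 0.

PROOF. Given $x\ne y$, take a self-avoiding path $x=x_0,\dots,x_n=y$ with $p(x_{i+1}-x_i)>0$ for each $i$. With positive probability, the arrows touching this path during $[0,1]$ consist exactly of $n$ successive sweeps

$$x_0\to x_1,\ \dots,\ x_{n-1}\to x_n.$$

These sweeps sort both lists of labels into increasing order along the path, so that no pair on the path is crossed afterward. By hypothesis, they only permute the vectors $(\ell(x_i),\ell'(x_i))$. Hence $(x,y)$ was not crossed at time 0. $\square$

Let $\mathcal K$ be the class of laws of real valued, homogeneous, concentrated fields such that $\varphi(0)$ is symmetric and, if $v$ is rational, uniform modulo 1. Under (A) or (B), every real valued weak limit of the flat process has its law in $\mathcal K$.

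LEMMA 5. *Let $\varphi,\varphi'$ be jointly homogeneous, with laws in $\mathcal K$. Suppose that, when they are run with the same arrows,*

$$\int_0^1\sum_zp(z)ER_u(0,z)\,du=0.$$

*Then $\varphi=\varphi'$ almost surely.*

PROOF. By homogeneity, the expected number of arrows in $[0,1]$ that join a crossed pair is zero. So Lemma 4 applies. In particular, for all $s,s'$, the configurations $\eta=1\{\ell>s\}$ and $\eta'=1\{\ell'>s'\}$ are almost surely ordered.

Let $\Sigma\subset R^2$ be the union over $x$ of the supports of $(\ell(x),\ell'(x))$. It is the support of $(\varphi(0),\varphi'(0))$, translated by all $(a,a)$ with $a\in V$. We claim that $\Sigma$ is monotone, that is, it does not contain points $(r_1,r_1')$ and $(r_2,r_2')$ with $r_1<r_2$ and $r_1'>r_2'$.

Suppose that it does, with the two points coming from sites $x_1$ and $x_2$. Take nondegenerate compact intervals $I\subset(r_1,r_2)$ and $I'\subset(r_2',r_1')$. There are $\beta,\varepsilon>0$ such that, for $s\in I$ and $s'\in I'$,

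$$P(\eta(x)<\eta'(x))\ge\beta\quad\text{if }|\hat x-\hat x_1|<\varepsilon,$$

$$P(\eta(x)>\eta'(x))\ge\beta\quad\text{if }|\hat x-\hat x_2|<\varepsilon.$$

Both sets of sites are infinite, since $d\ge2$. By concentration, we can choose finite subsets $B_1,B_2$ of them, and then levels $s\in I$ and $s'\in I'$, so that the variables $X_i=\eta(B_i)-\eta'(B_i)$ have arbitrarily small variances.

Because $\eta$ and $\eta'$ are ordered, $EX_1^-\ge\beta$ and $EX_2^+\ge\beta$. With the variances small enough, it follows that $P(X_1<0)>1/2$ and $P(X_2>0)>1/2$. For ordered configurations these two events are disjoint. This contradiction proves the claim.

Next we show that $r'-r$ is constant on $\Sigma$. If $V$ is dense and two points of $\Sigma$ had different values of $r'-r$, translating one of them along the diagonal would violate monotonicity.

If $V=Z$, the measure

$$\sum_{k\in Z}P\big((\varphi(0)+k,\varphi'(0)+k)\in\cdot\big)$$

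is carried by $\Sigma$, and both of its marginals are Lebesgue measure. Take two points of $\Sigma$ with $r_1\le r_2$ and $r_1'\le r_2'$. By monotonicity, the part of $\Sigma$ with first coordinate in $(r_1,r_2)$ has second coordinate in $[r_1',r_2']$. So $r_2-r_1\le r_2'-r_1'$. The reverse inequality follows in the same way.

Thus $\varphi'-\varphi$ is a deterministic constant. It is zero because both $\varphi(0)$ and $\varphi'(0)$ are symmetric. $\square$

PROPOSITION 4. *Assume* (A) *or* (B)*. If $t_n\to\infty$ and the flat process $\varphi_{t_n}$ converges weakly to a real valued field $\varphi^*$, then $\varphi^*$ is stationary.*

PROOF. Fix $r>0$. Let $\varphi'$ start from an independent copy of $\varphi_r$, and use the same arrows as $\varphi$. Then $\varphi'_t$ has the law of $\varphi_{t+r}$.

Along a subsequence, $(\varphi_{t_n},\varphi'_{t_n})$ converges to a pair $(\varphi^*,\varphi^{**})$. The law of $\varphi^{**}$ is that of $\varphi^*$ evolved for time $r$, and both laws belong to $\mathcal K$. By (7),

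$$\int_{t_n}^{t_n+1}\sum_zp(z)ER_u(0,z)\,du\to0.$$

Since $R$ is continuous and nonnegative, Fatou's lemma shows that the limiting pair satisfies the hypothesis of Lemma 5. Hence $\varphi^*=\varphi^{**}$. $\square$

LEMMA 6. *Let $\varphi,\varphi'$ be stationary fields with laws in $\mathcal K$, independent at time* 0 *and driven by the same arrows. Then, for each $\varepsilon>0$,*

$$\frac1t\int_0^tP(|\delta_u(0)|>\varepsilon)\,du\to0.$$

*In particular, $\mathcal K$ contains at most one stationary law.*

PROOF. The Cesàro averages of the law of the pair are tight. Any limit is jointly homogeneous and stationary, and has the same marginals. It suffices to show that $\varphi=\varphi'$ under such a limit. The fields need not be integrable, so we truncate.

Apply (4) to the bounded function $\Psi(a,a')=\Phi(T_Ka-T_Ka')$. The term in $\Delta_z$ that belongs to the site $z$ is $\Psi(\ell(z)-\hat z,\ \ell'(z)-\hat z)$.

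Suppose first that the shift by $\hat z$ is omitted. Since $T_K$ commutes with sorting, the resulting change is nonpositive. It equals $-R(0,z)$ when the four labels at 0 and $z$ lie in $[-K,K]$.

Restoring the shift alters $\Delta_z$ by at most $2|\hat z|$. It does not alter it at all if the four labels have absolute value at most $K-|\hat z|$.

Let $U_z$ be the largest of these four absolute values. By stationarity,

$$\sum_zp(z)E[R(0,z);\ U_z\le K]\le2\sum_zp(z)|\hat z|\,P(U_z>K-|\hat z|).$$

The right side tends to 0 as $K\to\infty$. Lemma 5 now applies. $\square$

We can now prove the main result.

THEOREM 2. *Suppose that $\langle m,v\rangle>0$, and that* (A) *or* (B) *holds. There is a family $\{\mu_s,\ s\in R\}$ of distinct extremal stationary measures, stochastically decreasing in $s$, such that*

$$\mu_s\{\eta:\eta\equiv1\text{ on }x+A\}=f_A(\langle x,v\rangle-s)$$

*for every finite nonempty $A$. Each $f_A$ is nondecreasing, with limits* 0 *and* 1 *at $-\infty$ and $\infty$.*

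*If $v$ is not exceptional, then the $f_A$ are continuous. In this case the $\mu_s$ are $v$-profile measures and depend continuously on $s$. If, in addition,* (A) *holds, then the law of $\eta^s_t$ in the flat process converges to $\mu_s$ as $t\to\infty$.*

PROOF. By Propositions 2–4 and Lemma 6, $\mathcal K$ contains exactly one stationary law. Let $\varphi^*$ have this law, and let $\mu_s$ be the law of $1\{\ell^*>s\}$. These measures are stationary and decreasing in $s$. The displayed formula holds with

$$f_A(r)=P\Big(\min_{a\in A}\ell^*(a)>-r\Big).$$

If $\mu_s=\mu_{s'}$ with $s<s'$, then $\varphi^*(0)$ almost surely avoids $(s,s']+V$. This is impossible if $V$ is dense. It is also impossible if $V=Z$, since $\varphi^*(0)$ is then uniform modulo 1. So the measures are distinct.

*Extremality.* Take two copies of $\varphi^*$ as in Lemma 6, and let $\eta_u,\eta'_u$ be their level sets at level $s$. For $\varepsilon>0$,

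$$P(\eta_u(x)\ne\eta'_u(x))\le P(|\delta_u(0)|>\varepsilon)+2P(s<\ell^*(x)\le s+\varepsilon).$$

So, for each cylinder function $F$, $E|F(\eta_u)-F(\eta'_u)|\to0$ in the Cesàro sense. The second copy is independent of the initial state of the first. Conditioning on that state gives

$$\frac1t\int_0^t\int\Big|E^\eta F(\eta_u)-\int F\,d\mu_s\Big|\,\mu_s(d\eta)\,du\to0.$$

If $\mu'$ is stationary and bounded by a multiple of $\mu_s$, the same limit holds with $\mu'(d\eta)$ in place of $\mu_s(d\eta)$. Then $\int F\,d\mu'=\int F\,d\mu_s$. Hence $\mu_s$ is extremal.

*Continuity.* It suffices to show that $\varphi^*(0)$ has no atoms. This is clear for rational $v$, so suppose that $V/V_H$ is infinite. Fix $r\in R$, and put

$$b(a)=P(\varphi^*(0)\in r+a+V_H),\qquad a\in V/V_H.$$

Apply (4) to the indicator of $r+a+V_H$. Arrows with $z\in H$ contribute nothing. For $z\notin H$, the arrows from 0 to $z$ and from $z$ to 0 have the same rate, and together they exchange the two labels at that rate. Therefore

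$$\sum_{z\notin H}p(z)\,[b(a+\hat z)+b(a-\hat z)-2b(a)]=0.$$

So $b$ is harmonic for an irreducible random walk on the infinite group $V/V_H$. Since $\sum_ab(a)\le1$, the maximum principle gives $b\equiv0$. In particular, $P(\varphi^*(0)=r)=0$.

*Convergence.* Under (A), the whole flat process is tight. Each of its limit points is stationary and belongs to $\mathcal K$, so $\varphi_t$ converges weakly to $\varphi^*$. In the absence of atoms, every level set converges as well. $\square$

**7. Properties of stationary profile measures.** We first show that there are no other extremal $v$-profile measures. For rational $v$, the ordering needed below is Theorem 6 of [3]. We adapt its proof so as to include irrational $v$, using continuity only for the two marginals of the coupling.

THEOREM 3. *Under the hypotheses of Theorem* 2*, suppose that $v$ is not exceptional. Then the extremal stationary $v$-profile measures are exactly $\{\mu_s,\ s\in R\}$.*

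PROOF. Let $\mu$ be such a measure, and fix $s$. Let $\nu$ be a stationary measure for the basic coupling, with marginals $\mu$ and $\mu_s$; any Cesàro limit from a product initial law will do. Let $a(x)$ be the rate, under $\nu$, of arrows that start at $x$ and join two discrepancies of opposite type. Each such arrow destroys both discrepancies.

Let $x^\perp$ be the component of $x$ orthogonal to $v$, and put

$$D_n=\{x:|\hat x|\le\sqrt n,\ |x^\perp|\le n\}.$$

The number of discrepancies in $D_n$ can increase only when one enters from outside. By stationarity,

$$\sum_{x\in D_n}a(x)\le\sum_z[p(z)+p(-z)]\sum_{x\in D_n,\ x+z\notin D_n}\nu\{\text{discrepancy at }x+z\}.$$

The inner sum has at most $C|z|n^{d-1}$ terms. For fixed $z$, only $O(n^{d-3/2})$ of them have $|\hat x+\hat z|\le\sqrt n$. The other terms tend to 0 uniformly, because both marginals are $v$-profile measures. By dominated convergence,

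$$\sum_{x\in D_n}a(x)=o(n^{d-1}).$$

For each $\varepsilon>0$, every point of the hyperplane $v^\perp$ lies within a bounded distance of a site with $|\hat x|<\varepsilon$. So the number of such sites with $|x^\perp|\le n/2$ is at least a positive multiple of $n^{d-1}$. It follows that there are sites $x_j$ with $\hat x_j\to0$ and $a(x_j+y)\to0$ for every $y$.

Let $\nu'$ be a weak limit of the translates of $\nu$ by $x_j$. It is stationary, and its marginals are $\mu$ and $\mu_s$, by the continuity in (1). Under $\nu'$, no arrow joins discrepancies of opposite type. By Lemma 4, applied to labels 0 and 1, the two configurations are ordered almost surely.

Each of the two orderings is preserved by the evolution. Conditioning on one that has positive probability gives a stationary coupling, which has the same marginals by extremality. Hence $\mu\le\mu_s$ or $\mu\ge\mu_s$.

The sets $\{s:\mu\le\mu_s\}$ and $\{s:\mu\ge\mu_s\}$ are closed and cover $R$. Neither is empty, since $\mu_s$ tends to the full configuration as $s\to-\infty$ and to the empty one as $s\to\infty$. So they intersect, and $\mu=\mu_s$ for some $s$. $\square$

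THEOREM 4. *Assume the hypotheses of Theorem* 2.

(a) *No $\mu_s$ is a product measure unless* (2) *holds for a positive multiple $w$ of $v$. This can happen for at most $2^d$ directions.*

(b) *Let $x,y\in Z^d$, with $\hat y>0$. Under $\mu_s$, the expected number of particles in $\{x-ky:k\ge0\}$ and the expected number of holes in $\{x+ky:k\ge0\}$ are both finite if $\sigma^2<\infty$, and both infinite otherwise.*

PROOF. (a) Almost every configuration under $\mu_s$ has both particles and holes. By stationarity and irreducibility, the densities $\alpha(x)$ lie in $(0,1)$. If $\mu_s$ is a product measure, statement 1 of the Introduction gives a vector $w$ satisfying (2). Since $\alpha(x)$ is a nonconstant, nondecreasing function of $\hat x$, $w$ is a positive multiple of $v$.

A solution of (2) is determined by its inner products with $d$ linearly independent vectors $z$ in the support of $p$. Each of these inner products is either 0 or $\log(p(z)/p(-z))$. So there are at most $2^d$ solutions.

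(b) The two expectations are

$$\sum_{k\ge0}P(\varphi^*(0)>s-\hat x+k\hat y)\qquad\text{and}\qquad\sum_{k\ge0}P(\varphi^*(0)\le s-\hat x-k\hat y).$$

By symmetry, each is finite exactly when $E|\varphi^*(0)|<\infty$. If $\sigma^2<\infty$, then (A) holds, and $\varphi^*$ is integrable by Proposition 2 and Fatou's lemma. The converse is Lemma 1(b). $\square$

There are infinitely many rational directions with $\langle m,v\rangle>0$ whenever $m\neq0$. So Theorems 2 and 4 answer Problem #5 as follows.

COROLLARY 1. *Suppose that $m\ne0$, and that either* (B) *holds, or $\int_0^\infty g(t)\,dt<\infty$ and $p$ has finite variance. Then there are uncountably many extremal stationary measures that are not product measures.*

For rational $v$, the density $f_{\{0\}}(-s)$ of $\mu_s$ at the origin takes every value in $(0,1)$. So Theorems 2 and 4 also supply the hypotheses of statement 4 of the Introduction.

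COROLLARY 2. *Suppose that $v\in Z^d$, $\langle m,v\rangle>0$ and* (A) *holds. Then the process started from any $v$-profile measure with summable tails converges weakly to a mixture of the $\mu_s$.*

**8. Open problems.** We list three questions that the arguments above do not settle.

1. *Remove the symmetry assumption.* Our hypotheses exclude, for example, the nearest neighbor process on $Z^2$ or $Z^3$ with a generic drift. In the proof of tightness, symmetry enters only through (11), the bound on the distribution of a second class particle. Sections 2 and 4 apply to every jump law with $\sigma^2<\infty$. For general $p$, the drift of the second class particle along the interface depends on its environment, and we do not know how to exclude trapping.

2. *Prove continuity in the exceptional directions.* The question is whether $\varphi^*(0)$ can have an atom. An atom would describe a layer of second class particles that is pinned at a fixed place along the interface.

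3. *Describe typical configurations when $\sigma^2=\infty$.* Under (B), Theorem 4 shows that a half-line pointing into the empty region contains infinitely many particles in expectation. We expect that it contains infinitely many almost surely, so that $\mu_s$ is not a blocking measure in the sense of [3].
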